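\documentclass{amsart}
\usepackage{amsmath,amssymb,natbib,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\ms}{\mathsf{mse}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\eqd}{\overset{d}{=}}

\begin{document}

\title[Eigenvectors of sparse non-Hermitian random matrices]{Central limit theorem for the eigenvectors of sparse non-Hermitian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $n\times n$ random matrices with independent entries and a fixed mean number $d>1$ of non-zero entries per row, such as the adjacency matrix of the directed Erd\H{o}s--R\'enyi graph. We prove that the entries of a suitably rescaled eigenvector are asymptotically distributed as a scale mixture of Gaussian laws. In the bulk of the spectrum, away from the origin, the mixing law solves the cavity equation of the Hermitized resolvent. At the edge, the limit satisfies the distributional equation predicted by Metz and Neri, and under a moment condition the mixing law is that of the limit of a branching martingale. The results hold simultaneously for all eigenvectors with more than $\log n$ non-zero entries.
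\end{abstract}

\maketitle

\section{Introduction}

Over the last decade, the eigenvectors of random matrices with independent entries have been described with increasing precision. For dense matrices, delocalization was proved in \cite{RV} and brought to its optimal form in \cite{CL}, while Gaussian statistics were obtained in \cite{DYYY}. For sparse matrices, \cite{AT} prove delocalization as long as the mean degree exceeds a certain power of $\log n$.

When the mean degree stays bounded, the available results mostly concern eigenvalues. For the directed Erd\H{o}s--R\'enyi graph of mean degree $d$, the spectral distribution converges by \cite{SSS}. All eigenvalues but one have modulus at most $\sqrt d+o(1)$ by \cite{BCN} and \cite{Coste}, and this radius is attained by \cite{CZ}. The eigenvector of the outlier is studied in \cite{BCN}. To our knowledge, the limit law of the entries has not been established for any other eigenvector. For regular digraphs of large degree, \cite{LLTTY} bound the size of the level sets of eigenvectors. Gaussian limits at bounded degree are known for \emph{undirected} graphs: see \cite{BS} and \cite{HHW} for regular graphs, and \cite{DM} for graphs covered by a tree of finite cone type. In those models the limiting tree is deterministic.

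In the present paper we determine the limit law in the directed Erd\H{o}s--R\'enyi model, with or without weights. Fix $d>1$ and a complex random variable $\xi$ such that
\begin{equation}\label{eq.hyp}
\E|\xi|^2<\infty,\qquad \E|\xi|^{-\kappa}<\infty\quad\text{for some }\kappa>0 .
\end{equation}
Let $A$ be the $n\times n$ matrix with entries $A_{vu}=C_{vu}\xi_{vu}$, where the $C_{vu}$ are Bernoulli variables of mean $d/n$, the $\xi_{vu}$ are copies of $\xi$, and all are independent. We read $C_{vu}=1$ as an edge $v\to u$. Put
\[
\phi(s)=d\,\E|\xi|^s,\qquad \rho=\inf_{0<s\le2}\phi(s)^{1/s}.
\]

On the basis of the cavity method, \citet[equation (7)]{MN} predicted that the entries of an eigenvector with eigenvalue $\la$ on the circle $|\la|^2=\phi(2)$ are distributed as a solution of
\begin{equation}\label{eq.MN}
X\eqd\frac1\la\sum_{i=1}^{N}\xi_iX_i ;
\end{equation}
see also \cite{NM}. Here $N$ is Poisson of mean $d$, the $\xi_i$ and $X_i$ are copies of $\xi$ and $X$, and all are independent. Their prediction, which they also formulate for other degree distributions, does not cover the interior of the spectrum. Informally, Theorems \ref{thm.bulk} and \ref{thm.edge} below say the following.

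\medskip
{\it With probability tending to one, every eigenvector with more than $\log n$ non-zero entries and with eigenvalue close to $\la$, where $0<|\la|<\rho$, can be rescaled so that its entries are approximately distributed as $\sqrt\Gamma\,Z$. Here $Z$ is a non-zero centered Gaussian variable, independent of $\Gamma$, and
\begin{equation}\label{eq.cavity}
\Gamma\eqd\frac{S}{|\la|^2+SQ},
\end{equation}
where $S$ and $Q$ are independent copies of $\sum_{i\le N}|\xi_i|^2\Gamma_i$. On the circle $|\la|^2=\phi(2)$ the prediction \eqref{eq.MN} is correct.}
\medskip

For adjacency matrices, this describes the eigenvectors in the whole spectrum, apart from the outlier and a neighborhood of the origin. We rescale by a quantile of the entries rather than by the Euclidean norm. The limit is therefore never degenerate, whether or not the Euclidean mass of the eigenvector is concentrated on few vertices.

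The proof in the bulk follows a strategy of \cite{BS}. One adds a Gaussian approximate eigenvector to the given one, bounds the entropy of the sum from above by a counting argument, and examines the case of equality along the heat flow. As in \cite{HHW}, the covariance of the added vector is built from the resolvent. In our situation the limiting tree is random, and the counting argument is sharp only after conditioning on the entire tree. It then shows that the entries are conditionally Gaussian, but says nothing about their conditional mean, which could be any eigenfunction that is a measurable function of the tree. We exclude such eigenfunctions by a second use of the same inequality, in which a small fraction of the edges is left undecided.

At the edge, an unconditional version of the entropy bound gives \eqref{eq.MN} directly. This is a fixed point equation for a smoothing transformation in the sense of \cite{DL}. To solve it, we apply the central limit theorem conditionally on the weights of a branching tree, as \cite{BLM} do for kinetic equations.

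Section \ref{sec.prelim} presents some examples and represents the resolvent on the limiting tree. The results are stated in Section \ref{sec.results} and proved in Section \ref{sec.proofs}.

\section{Examples and preliminary results}\label{sec.prelim}

\subsection{Examples}

\subsubsection*{Adjacency matrices and random signs}
If $|\xi|=1$, then $\phi\equiv d$ and $\rho=\sqrt d$. Both of our theorems apply for every $d>1$. At the edge, the mixing variable is the Kesten--Stigum limit of a Poisson branching process.

\subsubsection*{Gaussian weights}
If $\xi$ is a real standard Gaussian variable, then the bulk theorem applies for every $d>1$. The additional moment condition at the edge holds when $\log d>\E[\xi^2\log\xi^2]$, that is, for $d>2.07\ldots$, and then $\rho=\sqrt d$. The limit law at the edge has a finite fourth moment exactly when $d>3$.

\subsection{Probabilistic representation of the resolvent}\label{sec.rep}

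We replace the $C_{vu}$ by Poisson variables of mean $d_n/n$, where $d_n=d/(1-d/n)$, and give parallel edges independent weights. The probability that there are no parallel edges tends to $e^{-d^2/2}$, and conditionally on this event we recover the original model. It therefore suffices to work with the Poisson model. Each edge also receives an independent uniform label in $[0,1]$. The labels order the edges at a vertex and remove symmetries.

One step of the proof requires a random decomposition of the graph. Fix $\tau\in[0,1]$, and draw independently \emph{base} edges with mean degree $d_n-\tau/2$ and \emph{optional} edges with mean degree $\tau$. An optional edge $e$ carries a fair coin $\sigma_e\in\{0,1\}$ and is \emph{present} if $\sigma_e=1$. The base edges and the present edges form the \emph{true} graph, which follows the Poisson model. Each vertex also carries an independent Poisson variable $N_v$ of mean $\tau$. The case $\tau>0$ is applied only in Proposition \ref{prop.mean}.

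This marked graph converges locally to a Poisson Galton--Watson tree with edges in both directions and root $o$. We write $T$ for the tree with all its marks except the coins, and $\sigma_v$ for the coins on the optional edges leaving $v$. The tree is unimodular, so the mass transport principle applies, and whatever holds a.s.\ at the root holds a.s.\ at every vertex; see \cite{AL}. The \emph{out-tree} of $v$ consists of the vertices that can be reached from $v$, and its \emph{in-tree} of those from which $v$ can be reached. In the true tree each is infinite with probability $r$, the positive solution of $r=1-e^{-dr}$.

Fix $\la\ne0$ and $0<\eta\le1$. Let $B$ be the weighted adjacency matrix of the base edges minus $\la$ times the identity, and set
\[
\eta_v=\eta+N_v,\qquad \eta_v'=\eta+\#\{\text{optional edges leaving }v\}.
\]
Let $y$ be the circular complex Gaussian field with precision form
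\begin{equation}\label{eq.form}
\sum_v\eta_v|y_v|^2+\sum_v\frac{|(By)_v|^2}{\eta_v'} .
\end{equation}
Its covariance is the lower right block of the inverse of
\[
\mathbf M=\begin{pmatrix}\operatorname{diag}(\eta_v')&B\\-B^*&\operatorname{diag}(\eta_v)\end{pmatrix}.
\]
For $\tau=0$ the covariance is $\eta(B^*B+\eta^2)^{-1}$. We put $\Gamma_v=\E|y_v|^2$, and note that $\Gamma_v\le1/\eta_v$ and $\E|(By)_v|^2\le\eta_v'$.

Up to diagonal factors, $\mathbf M^{-1}$ is the resolvent of a weighted undirected graph. The adjacency operator of a locally finite unimodular weighted graph is a.s.\ essentially self-adjoint, and hence the entries of its resolvent are continuous under local convergence; see \citet[Section 2]{Bor}. Thus $y$ is defined on $T$, and its local covariances are the limits of those on the finite graphs.

Let $\partial$ consist of $o$ and the heads of the base edges leaving $o$. Write $(By)_o=\sum_{v\in\partial}b_vy_v$, so that $b_o=-\la$ and the other $b_v$ are edge weights. Call a sequence of finite marked graphs \emph{regular} if it converges locally to $T$, and if the number of edges, $\sum_vN_v$ and $\sum_{v,u}|B_{vu}|^2$ are $O(n)$. Parts (i) and (ii) below are the usual cavity equations; see \cite{RP}, \cite{BCC} and \cite{CZ}.

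\begin{proposition}\label{prop.rep}
{\rm(i)} Each base edge $e=(v\to u)$ of $T$ carries variables $g_e$ and $h_e$, which depend only on the side of $u$ and on the side of $v$, respectively. Given the edge, they are independent and distributed as $\Gamma_o$. Let $S_v$ be the sum of $|\xi_e|^2g_e$ over the base edges leaving $v$, and $Q_v$ the sum of $|\xi_e|^2h_e$ over those entering $v$. A superscript $e$ means that $e$ is omitted. Then
\begin{equation}\label{eq.rec}
\begin{gathered}
\frac1{g_e}=\eta_u+Q_u^e+\frac{|\la|^2}{\eta_u'+S_u},\qquad
\frac1{h_e}=\eta_v'+S_v^e+\frac{|\la|^2}{\eta_v+Q_v},\\
\frac1{\Gamma_v}=\eta_v+Q_v+\frac{|\la|^2}{\eta_v'+S_v}.
\end{gathered}
\end{equation}

{\rm(ii)} Put $q_o=\eta_o+Q_o$, and $q_u=1/g_e$ for $e=(o\to u)$. The vector $y_\partial$ has precision form
\begin{equation}\label{eq.star}
\sum_{v\in\partial}q_v|z_v|^2+\frac1{\eta_o'}\Big|\sum_{v\in\partial}b_vz_v\Big|^2 .
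\end{equation}
With $\Sigma=\eta_o'+\sum_{v\in\partial}|b_v|^2/q_v$ and $p_v=|b_v|^2/(q_v\Sigma)$, one has $q_v\Gamma_v=1-p_v$. If the numbers $p_v$ are defined in the same way for every row of $B$, then their sum over the rows containing a given vertex $u$ is $1-\eta_u\Gamma_u$.

{\rm(iii)} Let $\Lambda=|\la|^2+(\eta_o'+S_o)(\eta_o+Q_o)$. Along every regular sequence,
\begin{equation}\label{eq.Phi}
\frac1n\log\det\mathbf M\longrightarrow\Phi:=\E\log\Lambda-\E\sum_{e}\log(1+|\xi_e|^2g_eh_e),
\end{equation}
where the sum runs over the base edges leaving $o$.
\end{proposition}

\begin{proof}
Let $g_e$ be the variance of $y_u$ when the row $v$ is removed from \eqref{eq.form}, and define $h_e$ symmetrically from the upper left block of $\mathbf M^{-1}$. Removing a row disconnects the vertices that occur in it. Schur's complement formula then gives \eqref{eq.rec} and \eqref{eq.star}, and the Sherman--Morrison formula gives $q_v\Gamma_v=1-p_v$. Thus $p_v/\Gamma_v=1/\Gamma_v-q_v$ is the contribution of one row to $1/\Gamma_v$, which proves the last claim in (ii). The law of the base tree is invariant under reversing the edges and exchanging $\eta_v$ with $\eta_v'$, so $h_e\eqd g_e$.

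For (iii), add $t\ge0$ to all $\eta_v$ and $\eta_v'$. Both sides of \eqref{eq.Phi} are $2\log t+o(1)$ as $t\to\infty$, uniformly in $n$. The $t$-derivative of the left side is the normalized trace of $\mathbf M^{-1}$. It is bounded and converges to $\E[(\eta_o'+S_o+\eta_o+Q_o)/\Lambda]$. This is also the derivative of $\Phi$ with the $g_e$ and $h_e$ held fixed. The remaining terms cancel. Indeed,
\[
\frac{\eta_o+Q_o}{\Lambda}=\frac{h_e}{1+|\xi_e|^2g_eh_e}
\]
for every base edge $e$ leaving $o$, which disposes of the derivatives of the $g_e$. Those of the $h_e$ cancel in the same way after a mass transport from the tail of $e$ to its head.
\end{proof}

\section{Convergence results}\label{sec.results}

We first fix the normalization. ``With high probability'' (w.h.p.)\ means with probability tending to one as $n\to\infty$.

\begin{lemma}\label{lem.support}
There is $a_0\in(0,r)$, depending only on $d$, such that w.h.p.\ every eigenvector of $A$ with non-zero eigenvalue has either at most $\log n$ or more than $a_0n$ non-zero entries.
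\end{lemma}

The first alternative cannot be dropped, since an isolated loop occurs with probability bounded away from zero. We take $a_0$ small enough for Lemma \ref{lem.tail} to hold as well.

A vector $x\in\C^n$ is \emph{normalized} if the $\lceil a_0n\rceil$-th largest of the $|x_v|$ equals one. It is a \emph{$\delta$-eigenvector at $\la$} if it is normalized and, for some $\la'$ with $|\la'-\la|\le\delta$, the inequality $|(Ax-\la'x)_v|\le\delta$ holds for all but $\delta n$ indices $v$. By Lemma \ref{lem.support}, this covers a multiple of every eigenvector with more than $\log n$ non-zero entries and a non-zero eigenvalue within distance $\delta$ of $\la$.

Let $\mu_x=n^{-1}\sum_v\delta_{x_v}$. We say that the eigenvectors at $\la$ are \emph{attracted} by a set $\CM$ of laws on $\C$ if for every $\eps>0$ there is $\delta>0$ such that, w.h.p., every $\delta$-eigenvector $x$ at $\la$ has $\mu_x$ within Prokhorov distance $\eps$ of $\CM$.

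For a random variable $V\ge0$, let $\CM_\la(V)$ be the set of laws of $\sqrt V Z$, where $Z$ is a centered Gaussian variable in $\C=\mathbb R^2$, independent of $V$, such that
\begin{itemize}
\item $\P\{\sqrt V|Z|>1\}=a_0$;
\item $Z$ is circular, unless $\xi/\la$ is a.s.\ real.
\end{itemize}
Except in that real case, $\CM_\la(V)$ contains at most one law. In the real case a real eigenvector can be multiplied by any phase, so some freedom must remain.

\subsection{Convergence in the bulk}

Let $\Gamma^\eta$ denote $\Gamma_o$ for $\tau=0$. It is the limit in law of a uniformly chosen diagonal entry of $\eta((A-\la)^*(A-\la)+\eta^2)^{-1}$.

\begin{theorem}\label{thm.bulk}
Assume \eqref{eq.hyp}, and let $0<|\la|<\rho$. As $\eta\to0$, $\Gamma^\eta$ converges in law to a finite random variable $\Gamma$, which solves \eqref{eq.cavity} and satisfies $\P\{\Gamma>0\}=r$. The eigenvectors at $\la$ are attracted by $\CM_\la(\Gamma)$.
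\end{theorem}

The proof also identifies the source of the mixing: conditionally on the limiting tree, the entry at $v$ is a centered Gaussian variable with variance proportional to $\Gamma_v$.

\subsection{Convergence at the edge}

Let $|\la|^2=\phi(2)$. For a vertex $w$ in the out-tree of $o$, let $\beta_w$ be the product of the numbers $\xi_e/\la$ along the path from $o$ to $w$. Then $M_k=\sum_{|w|=k}|\beta_w|^2$ is a non-negative martingale, and we denote its limit by $W$.

\begin{theorem}\label{thm.edge}
Assume \eqref{eq.hyp}, and let $|\la|^2=\phi(2)$. The eigenvectors at $\la$ are attracted by the set of solutions of \eqref{eq.MN} with $\P\{|X|\ge1\}\ge a_0$. If in addition $\phi(s)<|\la|^s$ for some $s>2$, then they are attracted by $\CM_\la(W)$.
\end{theorem}

Under the additional condition, $|\la|=\rho$ by the convexity of $\log\phi$. Moreover, $\E W=1$ by \cite{Big}, since $M_1$ has a finite moment of order $s/2>1$ and $\phi(t)/|\la|^t$ has a negative derivative at $t=2$. When $\phi(4)<\phi(2)^2$, one finds $\E W^2=(1-\phi(4)/\phi(2)^2)^{-1}$. The kurtosis of the limit law then agrees with the inverse participation ratio computed in \cite{MN}.

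For adjacency matrices, cover the annulus $\{\eps\le|z|\le\sqrt d\}$ by finitely many of the discs provided by the two theorems, and recall that all eigenvalues but the largest have modulus at most $\sqrt d+o(1)$ in probability. This gives the following statement.

\begin{corollary}
Let $\xi=1$, $d>1$ and $\eps>0$. W.h.p.\ the following holds for every eigenvalue $\la'$ with $|\la'|\ge\eps$, other than the largest one, and every corresponding eigenvector $x$ with more than $\log n$ non-zero entries. After normalization, $\mu_x$ is within distance $\eps$ of $\CM_\la(V)$ for some $\la$ with $|\la-\la'|\le\eps$. Here $V=\Gamma$ if $|\la|<\sqrt d$, and $V=W$ if $|\la|=\sqrt d$.
\end{corollary}

\begin{remark}
The convergence is weak. We claim no rate, no convergence of moments, and no bound on the largest entries. We do not treat $\la=0$, nor the circle $|\la|=\rho$ for weights with $\rho^2<\phi(2)$.
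\end{remark}

\section{Proofs}\label{sec.proofs}

Throughout, $\zeta$ is a circular complex Gaussian variable with $\E|\zeta|^2=1$, independent of everything else. We write $H$ for differential entropy, $I$ for mutual information and $D$ for relative entropy. A subscript $T$ means that a quantity is computed under the conditional law given $T$.

\subsection{Tails of the eigenvectors (Lemma \ref{lem.support})}

The tails are controlled by the expansion of small sets. For a similar argument on regular digraphs, see \citet[Lemma 4.1]{HH}.

\begin{lemma}\label{lem.tail}
For every $\la\ne0$ there is a constant $C$ with the following property. For each $a\le a_0$ there is $\delta>0$ such that, w.h.p., all $\delta$-eigenvectors $x$ at $\la$ and all $t\ge1$ satisfy
\[
\#\{v:|x_v|>t\}\ge an\quad\Longrightarrow\quad\#\{v:|x_v|>a^Ct\}\ge(1+\log^{-2}a)\,an .
\]
\end{lemma}

\begin{proof}[Proof of Lemmas \ref{lem.support} and \ref{lem.tail}]
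Given vertex sets $U\subset U'$, call $v$ \emph{unbalanced} in either of two cases:
\begin{itemize}
\item $v\in U$, and no edge from $v$ ends in $U'$;
\item $v\notin U'$, exactly one edge from $v$ ends in $U'$, and this edge ends in $U$.
\end{itemize}
Consider triples $(U,U',F)$ such that $|U|=k$, $|U'\setminus U|\le ck$, $|F|\le ck$, and $F$ contains all unbalanced vertices. The rows are independent, so the expected number of such triples is at most
\[
\Big(\frac{en}k\Big)^k\Big(\frac{en}{ck}\Big)^{2ck}\Big(\frac{d_n(1+c)k}n\Big)^{(1-c)k}
\exp\Big(-(n-3k)\frac{d_nk}ne^{-2d_nk/n}\Big).
\]
We use this with $c=0$ and $k\le an$, omitting the second factor, and with $c=\log^{-2}a$ and $k=\lceil an\rceil$. In both cases the $k$-th root is close to $de^{1-d}<1$ when $a$ is small and $n$ is large, because $c\log(1/a)\to0$. Hence there are $a_0$ and $\theta<1$ such that the bound is at most $\theta^k$ for all $a\le a_0$ and large $n$.

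If $U=U'$ is the support of an eigenvector with non-zero eigenvalue, then no vertex is unbalanced. Summing $\theta^k$ over $k>\log n$ proves Lemma \ref{lem.support}.

For Lemma \ref{lem.tail}, call a row \emph{tame} if it has at most $M$ edges and the moduli of their weights lie in $[1/M,M]$. By \eqref{eq.hyp} we can take $M=a^{-C'}$ so that w.h.p.\ at most $a^2n$ rows are not tame. Suppose that the implication fails. Let $U$ consist of $\lceil an\rceil$ vertices with $|x_v|>t$, and let $U'=\{v:|x_v|>a^Ct\}$. Take $C$ large and $\delta\le a^C$. A tame row with residual at most $\delta$ cannot be unbalanced, since one of its terms would outweigh all the others. So at most $(a^2+\delta)n\le ck$ vertices are unbalanced, and we have produced a triple. W.h.p.\ there is none.
\end{proof}

Call a random field $(T,\sigma,x)$ \emph{attainable} if it arises as follows. Along a sequence of sizes $n$ there are random pairs $(G,x^n)$, where the law of the marked graph $G$ has density at most $n$ with respect to the model of Section \ref{sec.rep}. The graphs are regular, with deterministic bounds. The empirical law of $(G,x^n)$, rooted at a uniform vertex, converges in probability to the law of $(T,\sigma,x)$. For $\tau=0$, an \emph{eigenfield} at $\la$ is an attainable field such that
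\begin{equation}\label{eq.eigen}
\la x_o=\sum_{e=(o\to u)}\xi_ex_u\quad\text{a.s.},\qquad \E\log^2(1+|x_o|)<\infty .
\end{equation}

\begin{lemma}\label{lem.reduce}
Suppose that $\Law(x_o)\in\CM$ for every eigenfield at $\la$ satisfying
\[
\P\{|x_o|>1\}\le a_0\le\P\{|x_o|\ge1\}.
\]
Then the eigenvectors at $\la$ are attracted by $\CM$.
\end{lemma}

\begin{proof}
Otherwise there is $\eps>0$ such that, for every $\delta$, a $\delta$-eigenvector at distance at least $\eps$ from $\CM$ exists with probability not tending to zero. View its entries as points of the Riemann sphere. The laws of marked trees with marginal $T$ form a compact set, which the empirical laws approach w.h.p., whatever the vector is. Cover this set by finitely many small balls. One of them contains the empirical law of such a vector with probability bounded below along a subsequence. Condition on this event, and let $\delta$ and the radius tend to zero slowly. This yields an attainable field with values in the sphere, for which $\Law(x_o)$ has distance at least $\eps$ from $\CM$ if $x_o$ is finite.

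Define $a_j$ by $(1+\log^{-2}a_j)a_j=a_{j-1}$, and put $t_0=1$ and $t_j=a_j^{-C}t_{j-1}$. Lemma \ref{lem.tail} and induction give $\P\{|x_o|>t_j\}\le a_j$. Now $\log(1/a_j)$ is of order $j^{1/3}$ and $\log t_j$ is of order $j^{4/3}$. Therefore
\[
\P\{|x_o|>t\}\le\exp(-c(\log t)^{1/4})
\]
for large $t$. In particular $x_o$ is finite and has the required moment. The eigenvalue equation and the normalization pass to the limit, which contradicts the hypothesis.
\end{proof}

\subsection{Properties of the cavity variables}

Let $(\tau,\eta)\to(0,0)$. Along a subsequence, the base tree, marked with all the variables $g,h,\Gamma,p$, converges in law when these are regarded as elements of $[0,\infty]$. Every limit is unimodular and satisfies \eqref{eq.rec} with $\eta_v=\eta_v'=0$. Variables belonging to disjoint branches remain independent. For $\xi=1$, the fact that the limit does not vanish is proved in \cite{CZ}.

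\begin{lemma}\label{lem.cav}
Let $0<|\la|<\rho$. In every limit, a.s., all $g_e$ and $h_e$ are finite. Moreover, $g_e>0$ if and only if the head of $e$ has an infinite out-tree, and $h_e>0$ if and only if its tail has an infinite in-tree.
\end{lemma}

\begin{proof}
\emph{Finiteness.} Before the limit, two distinct vertices $u,v$ of one row satisfy
\[
|b_u|^2\Gamma_u=\Sigma p_u(1-p_u)\ge\Sigma p_up_v\ge p_u|b_v|^2\Gamma_v,
\qquad
1-\sum_{u\in\partial}p_u=\frac{\eta_o'}{\Sigma}\le\frac{\eta_o'}{|b_v|^2\Gamma_v}.
\]
In the limit, let $V_\infty=\{v:\Gamma_v=\infty\}$. By these inequalities, a row that meets $V_\infty$ has $\sum_{u\in V_\infty}p_u=1$. Each vertex receives total mass at most one from its rows. Mass transport gives
\[
\P\{\partial\cap V_\infty\ne\emptyset\}\le\P\{o\in V_\infty\}.
\]
Since $o\in\partial$, it follows that a.s.\ $o\in V_\infty$ whenever a child of $o$ is in $V_\infty$.

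Suppose that $\P\{g=\infty\}>0$. With positive probability, $o$ then has two outgoing edges with $g=\infty$ and an incoming edge with $h=\infty$. For either outgoing edge $e=(o\to u)$, \eqref{eq.rec} gives $h_e=0$, so that $1/\Gamma_u=1/g_e+|\xi_e|^2h_e=0$. But $\Gamma_o\le1/Q_o=0$, a contradiction.

\emph{Positivity.} Since $Q$ is finite, $g_e>0$ if and only if $S_u>0$ at the head $u$. So $g_e$ vanishes when the out-tree of $u$ is finite, and $\P\{g>0\}$ solves $t=1-e^{-dt}$. It remains to exclude that $g\to0$ in probability. Suppose that this happens.

Since $|\la|<\rho$, there is $\theta>0$ such that the numbers $c_e=|\xi_e/\la|^2(1+\theta)^{-2}$ satisfy $(1-\theta)d\,\E c_e^s>1$ for all $s\in[0,1]$. Call a base edge $e=(v\to u)$ in the out-tree of $o$ \emph{open} if $\eta_u+Q_u^e\le\theta|\la|^2$. These events are independent of each other and of the weighted out-tree, and their probability tends to one. Put $L_v=\min(1,\eta_v'+S_v)\ge\eta$. By \eqref{eq.rec},
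\[
L_v\ge\min\Big(1,(1+\theta)\sum_{e=(v\to u)\text{ open}}c_eL_u\Big).
\]
Iterate this $k$ times, where $(1+\theta)^k\eta\ge1$. The result is
\[
L_o\ge\inf_\Pi\sum_{w\in\Pi}\ \prod_{e\text{ from }o\text{ to }w}c_e ,
\]
where $\Pi$ ranges over the vertex sets that separate $o$ from infinity in the open tree, including $\{o\}$.

We now use the following result of \cite{Fal} and \citet[Theorem 3]{LP}. \emph{On a Galton--Watson tree of mean $\bar d$ with i.i.d.\ positive factors $c_e$, this infimum is a.s.\ positive on survival, provided that $\bar d\min_{0\le s\le1}\E c_e^s>1$.} Eventually the open tree contains a Poisson tree of mean $(1-\theta)d$. Hence $L_o$ does not tend to zero in probability, although $\eta_o'+S_o$ does. This is a contradiction. The claims about $h$ follow by symmetry.
\end{proof}

\subsection{An entropy inequality}

We begin with an elementary bound.

\begin{lemma}\label{lem.psi}
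There is a continuous, concave, non-decreasing function $\psi$ with $\psi(0)=0$ such that, for all random variables $X\in\C$ and $c\in[0,1]$,
\[
H(X+\sqrt c\,\zeta)\le\log(\pi e)+\psi\big(\E\log(1+|X|^2)\big).
\]
In particular, $I(X;X+\zeta)\le\psi(\E\log(1+|X|^2))$.
\end{lemma}

\begin{proof}
Bound the entropy by the cross entropy with the density
\[
\pi^{-1}\big[(1-\theta)e^{-|w|^2}+\theta(1+|w|^2)^{-2}\big],\qquad 0<\theta\le1/2 .
\]
Keep only the first term when $|X|\le1$, and only the second otherwise. This gives the claim with $\psi(t)=\inf_\theta(2\theta+Ct\log(1/\theta))$.
\end{proof}

Let $\CT\mu$ be the law of the right side of \eqref{eq.MN} when $X$ has law $\mu$. Put
\[
\Phi^*=\log(\pi e)+\E\log\eta_o'-\Phi .
\]
Given a field $x$, we set $Y=x+y$, where $y$ is conditionally independent of $(x,\sigma)$ given $T$. Part (a) of the next lemma belongs to the family of entropy inequalities in \cite{Bow} and \cite{BS}. The edge types in its proof are those of \cite{BC}.

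\begin{lemma}\label{lem.ent}
Let $(T,\sigma,x)$ be attainable, by means of uniformly bounded vectors.

{\rm(a)} One has
\[
\Phi^*\le\E\Big[H_T(Y_o)-\sum_{v\in\partial}H_T(Y_v)+H_T(Y_\partial\mid\sigma_o)\Big].
\]

{\rm(b)} Let $\tau=0$, $\mu=\Law(Y_o)$ and $U=\la^{-1}\sum_{e=(o\to u)}\xi_eY_u$. Then
\[
\Phi^*\le H(Y_o)-D\big(\Law(Y_o,U)\,\|\,\mu\otimes\CT\mu\big).
\]
\end{lemma}

\begin{proof}
Form $Y=x^n+y$ on the finite graph $G$. The empirical law of $Y$ on the rows converges in probability, jointly with any finite neighborhood in the graph. Indeed, its conditional mean converges because the local covariances do. For Lipschitz test functions supported on bounded neighborhoods, its conditional variance is $O(1/n)$ by the Gaussian Poincar\'e inequality, since the covariance of $y$ is at most $1/\eta$. The second moments of the entries converge as well. Furthermore, by \eqref{eq.Phi},
\begin{equation}\label{eq.lower}
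H(Y\mid G)\ge H(y\mid G)=n(\Phi^*+o(1)).
\end{equation}

(a) Fix a depth $\ell$, and round the marks by a finite partition whose boundaries have probability zero. The \emph{type} of an edge is its neighborhood of depth $\ell$ in the universal cover, with rounded marks and without coins. Cut each edge into two half-edges, both carrying its type. The type $t_v$ of a vertex lists the types of its half-edges, the outgoing ones in the order of their labels.

Let $\CD$ record the half-edges at each vertex with their types, the marks of the outgoing half-edges, the $N_v$, and the optional edges without their coins. A rematching of half-edges that respects the types leaves all types unchanged, by induction on the depth. Hence, in the unconditioned model and given $\CD$, the coins are independent and the base half-edges of each type are matched uniformly and independently. We have
\[
H(Y\mid G)=H(Y\mid\CD)-I(Y;G\mid\CD).
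\]

The first term is at most $nH(Y_o\mid t_o)$, where $o$ is a uniform vertex. Moreover,
\begin{equation}\label{eq.usc}
H(Y_o\mid t_o)=\log\pi+\E|Y_o|^2-\E D\big(\Law(Y_o\mid t_o)\,\|\,\Law(\zeta)\big).
\end{equation}
Relative entropy is lower semicontinuous, so the upper limit of \eqref{eq.usc} is at most its value on the tree.

For the second term, round $Y_v$ to $\hat Y_v$ by a finite partition of $\C$ with null boundaries. Let $F_v$ be a fixed bounded function of $t_v$, of $\sigma_v$, and of the values of $\hat Y$ in the row $v$. We require it to vanish outside finitely many types of positive limiting frequency. Let $\E'$ be the expectation when $\CD$ and $Y$ are frozen, while the matching and the coins are redrawn from the unconditioned model. The Donsker--Varadhan formula and the bound on the density of $G$ give
\begin{equation}\label{eq.DV}
I(Y;G\mid\CD)+\log n\ge\E\Big[\sum_vF_v-\log\E'\exp\sum_vF_v\Big].
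\end{equation}

For each relevant edge type, $\E'$ uniformly permutes a fixed list of $O(n)$ rounded values. This is the same as sampling from the list with replacement, conditioned on an event of probability at least $n^{-C}$. Under sampling with replacement, denoted by $\E''$, the $F_v$ are independent. Therefore
\[
\log\E'\exp\sum_vF_v\le\sum_v\log\E''e^{F_v}+O(\log n).
\]
Now let $n\to\infty$ in \eqref{eq.DV} and take the supremum over $F$. We obtain the mean relative entropy of $\Law(\sigma_o,\hat Y_\partial\mid t_o)$ with respect to a certain product measure. Among product measures, the product of the marginals gives the smallest value. Refining the partition of $\C$, we conclude that
\[
\liminf\frac1nI(Y;G\mid\CD)\ge
\E D\Big(\Law(\sigma_o,Y_\partial\mid t_o)\,\Big\|\,\Law(\sigma_o\mid t_o)\otimes\bigotimes_{v\in\partial}\Law(Y_v\mid t_o)\Big).
\]

Finally let $\ell\to\infty$ and refine the partition of the marks. By martingale convergence, the conditional laws given $t_o$ converge to those given $T$. Lower semicontinuity and Fatou's lemma allow us to replace $t_o$ by $T$, here and in \eqref{eq.usc}. The last relative entropy then equals $\sum_{v\in\partial}H_T(Y_v)-H_T(Y_\partial\mid\sigma_o)$. Comparison with \eqref{eq.lower} proves (a).

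(b) Repeat the argument with trivial $\CD$ and with $F_v=F(Y_v,\la^{-1}(AY)_v)$, where $F$ is bounded and continuous. Under $\E'$ the rows are now independent, and $\la^{-1}(AY)_v$ has asymptotically the law $\CT\mu$. Thus \eqref{eq.DV} gives the stated relative entropy directly.
\end{proof}

We next express (a) in terms of estimation errors. For $s>0$ put $Y^s=x+y/\sqrt s$, and write
\[
\ms(X\mid W)=\E_T\big|X-\E_T[X\mid W,\sigma_o]\big|^2 .
\]
Define
\[
\Delta=\int_0^1\sum_{v\in\partial}q_v\big[\ms(x_v\mid Y_v^s)-\ms(x_v\mid Y_\partial^s)\big]\,ds .
\]
Each bracket is non-negative. The resulting inequality is an entropic Brascamp--Lieb inequality, with the deficit supplied by the heat flow as in \cite{CLL}.

No moments of $x$ are needed to define $\Delta$, since estimating the signal is equivalent to estimating the noise. The errors are jointly continuous in the law of the signal, under weak convergence, and in the non-degenerate covariance of the noise. Indeed, the density of the observation and the posterior mean of the noise converge pointwise, and Jensen's inequality gives uniform integrability.

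\begin{proposition}\label{prop.master}
Let $(T,\sigma,x)$ be attainable with $\E\log^2(1+|x_o|)<\infty$, and put $R=\sum_{v\in\partial}b_vx_v$. Let $x'$ be a bounded function of $T$, and let $R'$ be a function of $(T,\sigma_o)$ with $\E\log(1+|R'|)<\infty$. Then
\begin{equation}\label{eq.master}
\begin{split}
\E\Delta+\E\sum_{v\in\partial}(1-p_v)I_T(\sigma_o;Y_v)
\le{}&\E\psi\big(\E_T\log(1+\eta_o|x_o-x'|^2)\big)\\
&+\E\psi\big(\E_T\log(1+|R-R'|^2/\eta_o')\big).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that the vectors are uniformly bounded; all the terms below are then integrable. Put $J_v=I_T(x_v;Y_v)$ and $J_\partial=I_T(x_\partial;Y_\partial\mid\sigma_o)$, so that
\[
H_T(Y_v)=H_T(y_v)+J_v,\qquad H_T(Y_\partial\mid\sigma_o)=H_T(y_\partial)+J_\partial .
\]
By \eqref{eq.star}, the covariance of $y_\partial$ has determinant $(\eta_o'/\Sigma)\prod_vq_v^{-1}$. We also have $q_o\Sigma=\Lambda$, and $1/(q_u\Gamma_u)=1+|\xi_e|^2g_eh_e$ for $e=(o\to u)$. Hence the Gaussian terms in Lemma \ref{lem.ent}(a) add up to exactly $\Phi^*$. What remains is
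\[
\E\Big[\sum_{v\in\partial}J_v-J_\partial\Big]\le\E J_o .
\]
The labels make $J_v$ an equivariant function of $(T,v)$. Mass transport and Proposition \ref{prop.rep}(ii) give $\E\sum_vp_vJ_v=\E[(1-\eta_o\Gamma_o)J_o]$. Therefore
\begin{equation}\label{eq.J}
\E\Big[\sum_{v\in\partial}(1-p_v)J_v-J_\partial\Big]\le\E[\eta_o\Gamma_oJ_o].
\end{equation}

We use the formula of \cite{GSV}. \emph{If $X$ is bounded and $N$ is an independent circular Gaussian vector with precision form $\mathcal Q$, then}
\[
I(X;X+N)=\int_0^1\E\,\mathcal Q\big(X-\E[X\mid X+N/\sqrt s]\big)\,ds .
\]
Since $J_v=I_T(\sigma_o;Y_v)+I_T(x_v;Y_v\mid\sigma_o)$ and $1-p_v=q_v\Gamma_v$, it gives
\begin{align*}
(1-p_v)J_v&=(1-p_v)I_T(\sigma_o;Y_v)+\int_0^1q_v\,\ms(x_v\mid Y_v^s)\,ds,\\
J_\partial&=\int_0^1\Big[\sum_{v\in\partial}q_v\,\ms(x_v\mid Y_\partial^s)+\frac1{\eta_o'}\ms(R\mid Y_\partial^s)\Big]ds .
\end{align*}
Errors can only increase when the noise increases. As $(By)_o$ has variance at most $\eta_o'$, the last term of $J_\partial$ contributes at most $I_T(R;R+\sqrt{\eta_o'}\,\zeta\mid\sigma_o)$. Similarly, $\Gamma_o\le1/\eta_o$ gives $\eta_o\Gamma_oJ_o\le I_T(x_o;\sqrt{\eta_o}\,x_o+\zeta)$. Subtracting $R'$ and $x'$ does not change these two quantities. Now \eqref{eq.J}, Lemma \ref{lem.psi} and the concavity of $\psi$ prove \eqref{eq.master}.

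In general, apply this to $x^K_v=x_v\min(1,K/|x_v|)$ and let $K\to\infty$. The left side is lower semicontinuous. The right side converges by dominated convergence, because $\E\sum_{v\in\partial}\log(1+|x_v|)<\infty$ by mass transport and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of convergence in the bulk (Theorem \ref{thm.bulk})}

Let $0<|\la|<\rho$. Call a vertex \emph{active} if its out-tree is infinite. The \emph{core} consists of the active vertices whose in-tree is also infinite. A solution of the eigenvalue equation vanishes at inactive vertices.

We shall use twice that a.s.\ every directed path of active vertices reaches the core after finitely many steps. More precisely, the descendants of $o$ with finite in-trees form a finite set. Indeed, they are the individuals of a branching process of mean $de^{-dr}=d(1-r)<1$.

\begin{proposition}\label{prop.gauss}
Let $x$ be an eigenfield at $\la$. Fix any limit in Lemma \ref{lem.cav} with $\tau=0$, taken conditionally independent of $x$ given $T$. There is a centered Gaussian variable $Z$, with a deterministic law that is circular unless $\xi/\la$ is a.s.\ real, such that a.s.
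\[
\Law_T(x_o)=\Law\big(m_o+\sqrt{\Gamma_o}\,Z\big),\qquad m_o=\E_Tx_o .
\]
On the right, $m_o$ and $\Gamma_o$ are held fixed.
\end{proposition}

\begin{proof}
\emph{Step 1: the deficit vanishes.} With $x'=0$ and $R=R'=0$, inequality \eqref{eq.master} shows that $\E\Delta\to0$ as $\eta\to0$. The vector $x_\partial$ lies in the space $L$ of those $z$ which satisfy $\sum_vb_vz_v=0$ and vanish at inactive vertices. Thus $\ms(x_v\mid Y^s_\partial)$ depends only on the restriction of \eqref{eq.star} to $L$, which is
\begin{equation}\label{eq.L}
\sum_{v\text{ active}}q_v|z_v|^2 .
\end{equation}
By Lemma \ref{lem.cav}, the limits of $q_v$ and $\Gamma_v$ at active vertices are finite and positive, except that $q_o=Q_o$ vanishes when $o$ is outside the core. In either case \eqref{eq.L} is positive definite on $L$.

The law of $T$ does not depend on $\eta$, so the convergence in Lemma \ref{lem.cav} holds jointly with $\Law_T(x_\partial)$. By the continuity of the errors and Fatou's lemma, $\Delta=0$ a.s.\ for the limiting parameters. By continuity in $s$, its integrand vanishes at $s=1$.

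Let now $N$ be the Gaussian vector on $L$ with precision form \eqref{eq.L}, and redefine $Y=x_\partial+N$. By \eqref{eq.rec}, $N_v$ has variance $\Gamma_v$. Put
\[
f_v(w)=\E_T\big[x_v\mid x_v+\sqrt{\Gamma_v}\,\zeta=w\big].
\]
This smooth function depends on the vertex $v$, but not on the row in which $v$ is considered. By Pythagoras' theorem, the vanishing of the integrand means that
\begin{equation}\label{eq.rigid}
\E_T[x_v\mid Y=z]=f_v(z_v)\qquad\text{for all $z\in L$ and all active $v\in\partial$ with $q_v>0$.}
\end{equation}
We also recall Tweedie's formula: $f_v(w)-w$ is $\Gamma_v/2$ times the gradient of the logarithm of the density of $x_v+\sqrt{\Gamma_v}\,\zeta$.

\emph{Step 2: the core.} Let $o$ be in the core. Then \eqref{eq.rigid} holds for all active $v\in\partial$, and its left side defines a vector in $L$. Hence the functions $F_v(z)=b_vf_v(z/b_v)$ satisfy
\[
\sum_vF_v(z_v)=0\qquad\text{whenever}\qquad\sum_vz_v=0,
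\]
with both sums over the active vertices of $\partial$. If $o$ has at least two active children, differentiation shows that all $F_v$ have the same constant real differential. If $o$ has one active child $u$, then $F_o(z)=-F_u(-z)$. Following the active children, we a.s.\ reach a vertex with at least two of them. So at every vertex of the core,
\[
f_v(w)=\alpha_vw+\beta_v\bar w+\text{const},
\]
and along every edge $e=(v\to u)$ of the core,
\begin{equation}\label{eq.cocycle}
\alpha_u=\alpha_v,\qquad \beta_u=\omega_e\beta_v,\qquad \omega_e=\frac{\la\bar\xi_e}{\bar\la\xi_e}.
\end{equation}
By Tweedie's formula, $x_v+\sqrt{\Gamma_v}\,\zeta$ is conditionally Gaussian, and hence so is $x_v$. If $K_v$ is its real covariance matrix, then the linear part of $f_v$ is $K_v(K_v+\Gamma_v/2)^{-1}$. Thus $K_v/\Gamma_v$ is determined by $(\alpha_v,\beta_v)$, and it is circular exactly when $\beta_v=0$.

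\emph{Step 3: the coefficients are deterministic.} Consider a two-sided directed path $(u_i)_{i\in\mathbb Z}$. Attach to each $u_i$ further Poisson numbers of incoming and outgoing edges, leading to independent copies of $T$. Rooted at $u_0$, this tree has the law of $T$ weighted by the product of the Kesten--Stigum limits of the out-tree and the in-tree; see \cite{LPP}. That law is equivalent to the law of $T$ conditioned on $o$ being in the core. The path is selected from $T$ by a random rule that does not involve $\eta$, so the limit of Lemma \ref{lem.cav} carries over to this tree.

Let $\chi_i$ collect the marks of the edge $u_i\to u_{i+1}$, the side trees at $u_i$, and their contributions $S_i^\circ$ and $Q_i^\circ$ to $S_{u_i}$ and $Q_{u_i}$. The $\chi_i$ are i.i.d. Along the path,
\[
\frac1{g_i}=Q_i^\circ+\frac{|\la|^2}{S_i^\circ+|\xi_i|^2g_{i+1}} .
\]
The map $\log g_{i+1}\mapsto\log g_i$ is $1$-Lipschitz, and its range has length $\log(1+|\la|^2/(S_i^\circ Q_i^\circ))$. A.s.\ the infimum of these lengths over $i\ge0$ is zero. So the $g_i$ are functions of the sequence $(\chi_i)$, and the same holds for the $h_i$. Consequently $\alpha_{u_0}$ and $\beta_{u_0}$ are functions of this sequence.

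By \eqref{eq.cocycle} and the ergodicity of the shift, $\alpha$ and $|\beta|$ are constant. Suppose that $|\beta|>0$. Approximate $\beta_{u_0}/|\beta|$ within $\eps$ in $L^1$ by a function of modulus one of $\chi_{-\ell},\dots,\chi_\ell$. The relation $\beta_{u_k}=\omega_0\cdots\omega_{k-1}\beta_{u_0}$ and independence then give
\[
|\E\omega_0|^{k-2\ell-1}\ge1-2\eps\qquad\text{for all large }k.
\]
So $\omega_0$ is a.s.\ constant. Since the shift is mixing, this constant is $1$ and $\beta$ is constant. Finally, $\omega_0=1$ means that $\xi/\la$ is real. This proves the proposition on the core.

\emph{Step 4: the remaining vertices.} If $o$ is inactive, then $x_o=0$ and $\Gamma_o=0$. Let $o$ be active and outside the core. Then $q_o=0$, and the $N_u$ at its active children are independent, with variances $\Gamma_u=g_e$. By Tweedie's formula, \eqref{eq.rigid} says that the density of $(Y_u)_u$ is the product of its marginals. The $x_u$ are therefore conditionally independent. Moreover, $\Gamma_o=\sum_e|\xi_e/\la|^2\Gamma_u$. Hence the claim holds at $o$ if it holds at the children of $o$. A finite induction from the core completes the proof.
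\end{proof}

The conditional mean $m$ is a measurable function of the rooted tree and satisfies the eigenvalue equation. Since $x_o-m_o$ is conditionally symmetric, $\P\{|m_o|>t\}\le2\P\{|x_o|>t\}$. So the next proposition applies to it.

\begin{proposition}\label{prop.mean}
Let $0<|\la|<\rho$. If a measurable function $m$ of the rooted true tree satisfies \eqref{eq.eigen}, then $m=0$ a.s.
\end{proposition}

\begin{proof}
Suppose that $m$ is not a.s.\ zero. Choose bounded continuous functions $m^\ell$ of the neighborhood of radius $\ell$ such that $\E\log^2(1+|m_o-m_o^\ell|)\to0$. For $\tau>0$, let $x_v$ be the value of $m$ on the true tree rooted at $v$. Evaluating $m^\ell$ on the finite graphs, with $\ell\to\infty$ slowly, shows that $x$ is attainable. Choose $\eta=\eta(\tau)\le\tau$ so small that
\[
\psi\big(\E\log(1+\eta|m_o|^2)\big)\le\tau^2 .
\]
We show that, as $\tau\to0$, the two sides of \eqref{eq.master} have incompatible orders.

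\emph{The right side.} Let $x'=0$ if $N_o=0$. Otherwise, let $x'$ be the value of $m^\ell$ on the base tree. By the eigenvalue equation,
\[
R=-\sum\xi_ex_u,
\]
where the sum runs over the present optional edges $e=(o\to u)$. Define $R'$ by the same sum, with $x_u$ replaced by the value of $m^\ell$ on the tree formed by the base edges and these edges. On $\{N_o=0\}$ the first term of \eqref{eq.master} contributes at most $\tau^2$. The second term vanishes unless an optional edge leaves $o$. The two remaining events each have probability at most $\tau$.

Given the true tree, each of its edges is optional with probability $\tau/(2d)$, independently, and the $N_v$ are independent of all edges. So, conditionally on either of the two events, a fixed neighborhood of $o$ contains no further optional edge with probability $1-O(\tau)$. The law of $x$ does not depend on $\tau$, which provides uniform integrability of the logarithms. By Jensen's inequality on each event, the right side of \eqref{eq.master} is at most $\tau(\eps_\ell+o(1))$, where $\eps_\ell\to0$ as $\ell\to\infty$.

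\emph{The left side.} We keep only the event that exactly one optional edge $e=(o\to w)$ leaves $o$. It has probability $\tau e^{-\tau}$. Let $T^0$ be a copy of the true tree. Obtain $T^1$ from it by adding the edge $e$, leading to an independent copy rooted at $w$. The law of $T^1$ is absolutely continuous with respect to that of $T^0$. Hence $m$ has well-defined values $m^0$ and $m^1$ on these two trees, and
\begin{equation}\label{eq.jump}
\sum_{v\in\partial}b_v(m^1_v-m^0_v)=-\xi_em^1_w .
\end{equation}
As $\tau\to0$, the base tree converges to $T^0$. By the same local approximation as above, $\Law_T(x_\partial\mid\sigma_e=j)$ converges jointly to the point mass at $m^j_\partial$, for $j=0,1$.

The conditioning does not affect the cavity variables that point towards $o$. Pass to a subsequence along which they converge as in Lemma \ref{lem.cav}. Then $\Sigma$ tends to $1+S_o+|\la|^2/Q_o$, which is finite on the event $E$ that the in-tree of $o$ is infinite. Before the limit we have $1-p_v\ge1/\Sigma$ and $\Gamma_v\le\Sigma/|b_v|^2$. Data processing and lower semicontinuity therefore give
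\[
\liminf\frac1\tau\,\E\sum_{v\in\partial}(1-p_v)I_T(\sigma_o;Y_v)
\ge\E\Big[\frac{\mathbf 1_E}{\Sigma}\sum_{v\in\partial}I\big(\sigma_e;\,b_vm_v^{\sigma_e}+\sqrt\Sigma\,\zeta\big)\Big].
\]
In the last mutual information, only $\sigma_e$ and $\zeta$ are random.

By \eqref{eq.jump}, the sum is positive whenever $m^1_w\ne0$. The values of $m$ are determined linearly by those on the core, so $m$ is non-zero at some vertex of the core with positive probability. Such a vertex is the head of an edge whose tail has an infinite in-tree. By mass transport and the Mecke formula for the edges leaving $o$, it follows that $\P(E\cap\{m_w^1\ne0\})>0$. The lower limit is thus a positive constant that does not depend on $\ell$. For large $\ell$, this contradicts the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.bulk}]
Let $\Gamma$ be any limit point in law of $\Gamma^\eta$. By Lemma \ref{lem.cav} it is finite, solves \eqref{eq.cavity}, and is positive with probability $r$. By Propositions \ref{prop.gauss} and \ref{prop.mean}, every eigenfield has $x_o\eqd\sqrt\Gamma Z$. The normalization in Lemma \ref{lem.reduce} forces $Z\ne0$, and then $\P\{\sqrt\Gamma|Z|>1\}=a_0$. So the eigenvectors at $\la$ are attracted by $\CM_\la(\Gamma)$.

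It remains to show that there is only one limit point. Let $\Gamma'$ be another. The law of $\Gamma^\eta$ depends only on $|\la|$, so we may assume that $\xi/\la$ is not a.s.\ real. Take a small $\eta$ from the sequence defining $\Gamma'$, and consider the field $y$ on the finite graph. The empirical law of its entries is close to that of $\sqrt{\Gamma'}\,\zeta$, and the entries of $(A-\la)y$ have variance at most $\eta$. As $a_0<r$, normalizing $y$ multiplies it by a factor close to a positive constant. With probability at least $1/2$ the result is a $\delta$-eigenvector, where $\delta\to0$ as $\eta\to0$.

By the first part of the proof, $\sqrt{\Gamma'}\,\zeta$ has the law of a multiple of $\sqrt\Gamma\,\zeta$. Taking characteristic functions gives $\Gamma'\eqd c\,\Gamma$ for some $c>0$. Both laws solve \eqref{eq.cavity}, so
\[
\frac S{|\la|^2+c^2SQ}\eqd\frac S{|\la|^2+SQ}.
\]
For $c\ne1$ these two variables are ordered, strictly so on the event $\{SQ>0\}$, which has positive probability. Hence $c=1$.
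\end{proof}

\subsection{Proof of convergence at the edge (Theorem \ref{thm.edge})}

Here $\tau=0$ and $|\la|^2=\phi(2)$.

\begin{lemma}\label{lem.fixed}
For every eigenfield at $\la$, the law of $x_o$ solves \eqref{eq.MN}.
\end{lemma}

\begin{proof}
The variables $\tilde S=\eta+S_o$ and $\tilde Q=\eta+Q_o$ are i.i.d., and $\Gamma_o(|\la|^2+\tilde S\tilde Q)=\tilde S$. Since $\E\tilde S=\eta+|\la|^2\E\Gamma_o$, taking expectations gives
\[
\E\frac{\tilde S^2\tilde Q}{|\la|^2+\tilde S\tilde Q}=\eta .
\]
Thus $\tilde S$, and with it $\Gamma_o$, tends to zero in probability as $\eta\to0$. The integrand increases with $\tilde Q$, and $\tilde Q\ge\eta$. Hence $\E[\tilde S^2/(|\la|^2+\tilde S)]\le1$, and $\E\tilde S\le1+|\la|^2$. So $\log\Lambda$ is uniformly integrable, and
\[
\limsup_{\eta\to0}\Phi\le\lim_{\eta\to0}\E\log\Lambda=\log|\la|^2 .
\]

Apply Lemma \ref{lem.ent}(b) to the truncated field $x^K$, and put $R^K=\sum_vb_vx_v^K$. The relative entropy in that lemma equals $I(Y_o;U)+D(\Law(U)\,\|\,\CT\mu)$, and $I(Y_o;U)\ge H(Y_o)-H(U-Y_o)$. Moreover, $\la(U-Y_o)=R^K+(By)_o$, where the last term is conditionally Gaussian with variance at most $\eta$. Lemma \ref{lem.psi} now gives
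\[
D\big(\Law(U)\,\|\,\CT\mu\big)\le\Phi-\log|\la|^2+\psi\big(\E\log(1+|R^K|^2/\eta)\big).
\]
The last term vanishes as $K\to\infty$, by dominated convergence. Let $\eta\to0$, with $K=K(\eta)\to\infty$ fast enough. Both $Y_o$ and $U$ then converge in law to $x_o$, and $\CT$ is weakly continuous. Hence $\Law(x_o)=\CT\Law(x_o)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.edge}]
The first claim follows from Lemmas \ref{lem.reduce} and \ref{lem.fixed}. For the second, we solve \eqref{eq.MN} by conditioning on the weights, as in \citet[Section 4.2]{BLM}. A general theory of such equations in $\C$ is given in \cite{MM}. Iteration of \eqref{eq.MN} yields
\begin{equation}\label{eq.iter}
X\eqd\sum_{|w|=k}\beta_wX_w ,
\end{equation}
where the $X_w$ are copies of $X$, independent of each other and of the tree. We have $M_k\to W$ with $\E W=1$. Moreover, $\max_{|w|=k}|\beta_w|\to0$ in probability, because
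\[
\E\sum_{|w|=k}|\beta_w|^s=\big(\phi(s)/|\la|^s\big)^k\to0 .
\]

We first show that $X$ has finite variance. Let $\varphi$ be its characteristic function on $\mathbb R^2$, and let $\tilde X$ be the difference of two independent copies of $X$. Put $v_K=\E[|\tilde X|^2;|\tilde X|\le K]$. For $|t|\le1/K$,
\[
|\varphi(t)|\le\exp\big(-c\,\E[\langle t,\tilde X\rangle^2;|\tilde X|\le K]\big).
\]
By \eqref{eq.iter}, $\varphi(t)=\E\prod_w\varphi(\bar\beta_wt)$. When all the $\beta_w$ are small enough, the modulus of the product is at most $e^{-c\mathcal Q(t)}$, where $\mathcal Q$ is a non-negative quadratic form with trace $v_KM_k$. Its largest eigenvalue is at least half the trace. Averaging over a circle and letting $k\to\infty$, we obtain, for every $t>0$,
\[
\frac1{2\pi}\int_0^{2\pi}|\varphi(te^{i\theta})|\,d\theta
\le\frac1{2\pi}\,\E\int_0^{2\pi}\exp\Big(-\frac c2\,t^2v_KW\cos^2\theta\Big)d\theta .
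\]
If $v_K\to\infty$, the right side tends to $\P\{W=0\}<1$. This is impossible for small $t$. So $\E|X|^2<\infty$.

Taking second moments in \eqref{eq.MN} gives $\E|X|^2=\E|X|^2+|\E X|^2$, so $X$ is centered. Likewise,
\[
\E X^2=d\,\E(\xi/\la)^2\;\E X^2 .
\]
Since $d\,\E|\xi/\la|^2=1$, this forces $\E X^2=0$ unless $\xi/\la$ is a.s.\ real. In both cases, the conditional covariance matrix of the sum in \eqref{eq.iter} is $M_k$ times that of $X$. Lindeberg's condition holds because the largest weight tends to zero. The central limit theorem, applied conditionally on the tree, gives $X\eqd\sqrt WZ$, where $Z$ is Gaussian with the covariance of $X$. Lemma \ref{lem.reduce} concludes the proof.
\end{proof}

\end{document}
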